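\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Dir}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Bartnik mass with nearly round boundary data]{Bartnik's minimization conjecture near Schwarzschild boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bartnik's static minimization conjecture, for outer-minimizing extensions, in a neighborhood of every round sphere with constant positive mean curvature and positive Brown-York mass. The Bartnik mass of such data is attained by exactly one extension, and this extension is static vacuum. The mass need not be small, and the competing extensions need not be close to the static one.
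\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a two-sphere with a metric $\gamma$ and a function $H$, for example the induced metric and the mean curvature of the boundary of a compact three manifold with nonnegative scalar curvature. Two basic questions on quasi-local mass are the following: {\it how much mass must an asymptotically flat manifold with boundary data $(\Sigma,\gamma,H)$ have, and which manifold has the least?}

By an {\it extension} of $(\Sigma,\gamma,H)$ we mean a smooth metric $g$ on a manifold diffeomorphic to $\R^3$ minus an open ball, with boundary identified with $\Sigma$, such that:
\begin{itemize}
\item in some chart at infinity, $\p^j(g-g_e)=O(|x|^{-\tau'-j})$ for $j\le 2$ and some $\tau'\in(\frac12,1)$, where $g_e$ is the Euclidean metric;
\item the scalar curvature $R_g$ is nonnegative and integrable;
\item $g$ induces $\gamma$, and $\Sigma$ has mean curvature $H$ for the normal pointing to infinity.
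\end{itemize}
The unit sphere in $\R^3$ has $H=2$. An extension is {\it admissible} if $\Sigma$ is outer-minimizing, that is, no surface enclosing $\Sigma$ has smaller area. The Bartnik mass \cite{B89}, in the outer-minimizing form due to Bray \cite{Bray}, is
$$
\m_B(\Sigma,\gamma,H)=\inf\{\m(g):\ g\text{ is an admissible extension}\},
$$
where $\m$ is the ADM mass. The following bounds are due to Huisken-Ilmanen \cite{HI} and Shi-Tam \cite{ST02} respectively.

\begin{thm}\label{t-known}
Every admissible extension satisfies
\begin{equation}\label{e-HI}
\m(g)\ge \m_H(\Sigma,g):=\sqrt{\frac{|\Sigma|}{16\pi}}\Big(1-\frac1{16\pi}\int_\Sigma H^2\Big).
\end{equation}
If $\gamma$ has positive Gaussian curvature and $H>0$, then
$$
\m_B\le \m_{BY}:=\frac1{8\pi}\int_\Sigma(H_e-H),
$$
where $H_e$ is the mean curvature of the isometric embedding of $(\Sigma,\gamma)$ in $\R^3$.
\end{thm}

The second bound comes from a quasi-spherical extension. The same extension proves that $\m_{BY}\ge0$ for boundaries of manifolds with nonnegative scalar curvature, and Shi and Tam \cite{ST19} combine it with the Hawking mass to get rigidity for quasi-positive data. In general it is not the best extension. Bartnik conjectured \cite{B89} that the infimum is attained by a {\it static vacuum} metric, that is, a metric $g$ with a positive function $N$, tending to $1$ at infinity, such that
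$$
N\Ric_g=\nabla^2N,\qquad \Delta_gN=0.
$$
We prove this near all round data with $H>0$ and $\m_{BY}>0$. Let $\sigma$ be the metric of the unit sphere.

\begin{thm}\label{t-main}
Let $r_0>0$ and $0<H_0<2/r_0$ be constants. There is $\e>0$ such that the following are true for all smooth $(\gamma,H)$ on $\Sigma=\mathbb S^2$ with $\|\gamma-r_0^2\sigma\|_{C^5}+\|H-H_0\|_{C^5}<\e$.
\begin{enumerate}
\item[(i)] \underline{Existence}: $\m_B(\Sigma,\gamma,H)$ is attained by an admissible extension which is static vacuum.
\item[(ii)] \underline{Uniqueness}: Every admissible extension with mass $\m_B(\Sigma,\gamma,H)$ is isometric to this one, by an isometry which is the identity on $\Sigma$.
\end{enumerate}
\end{thm}

The data $(r_0^2\sigma,H_0)$ are those of a coordinate sphere in the Schwarzschild manifold of mass $m_0=\frac{r_0}2(1-\frac14r_0^2H_0^2)$, which is given on $\{|x|>m_0/2\}$ by
$$
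g_0=\varphi^4g_e,\qquad \varphi=1+\frac{m_0}{2|x|},\qquad N_0=\frac{2-\varphi}{\varphi}.
$$
The ratio $2m_0/r_0$ can be any number in $(0,1)$, so the sphere may be arbitrarily close to the horizon. Theorem \ref{t-main} follows from a comparison theorem in which the boundary need not be round. We write $\la x\ra=(1+|x|^2)^{1/2}$ and $\|v\|_{C^l_{-\tau}}=\sum_{j\le l}\sup\la x\ra^{\tau+j}|\p^jv|$.

\begin{thm}\label{t-comparison}
Let $m_0>0$ and $\tau\in(\frac12,1)$. Let $\Omega\subset\R^3$ be a bounded domain which contains $\{|x|\le m_0/2\}$ and whose boundary $\Sigma$ is a smooth sphere. Put $E=\R^3\setminus\Omega$. There is $\e>0$ with the following property. Assume that:
\begin{enumerate}
\item[(a)] $(\bar g,N)$ is smooth and static vacuum on $E$, and $\|(\bar g-g_0,N-N_0)\|_{C^4_{-\tau}(E)}<\e$;
\item[(b)] $g$ is an admissible extension of the boundary data of $\bar g$.
\end{enumerate}
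Then:
\begin{enumerate}
\item[(i)] \underline{Minimality}: $\m(g)\ge \m(\bar g)$.
\item[(ii)] \underline{Rigidity}: If $\m(g)=\m(\bar g)$, then $g$ is isometric to $\bar g$, by an isometry which is the identity on $\Sigma$.
\end{enumerate}
\end{thm}

Let us compare this with earlier work. Under suitable hypotheses a minimizer, if there is one, is static \cite{Corvino,AJ}. Minimizers do not always exist \cite{MS,AJ}, so the data must be restricted. The classical examples where the infimum is attained are surfaces in Euclidean space and in the Schwarzschild manifolds; see the account in \cite{Wiygul}. Static extensions have been constructed near Euclidean data \cite{Miao03,Anderson,AH22}, and near Schwarzschild spheres by Ellithy \cite{Ellithy} and by Alexakis, An, Ellithy and Huang \cite{AAEH}. By themselves they only bound $\m_B$ from above. Recently An and Huang \cite{AH26} studied strict stability of the mass at static metrics in connection with Bartnik's conjectures. The difficulty in Theorem \ref{t-comparison} is that a second variation only sees metrics near $\bar g$, while $g$ may have thin necks and deep wells, with no bound on its curvature. To our knowledge, Theorem \ref{t-main} is the first determination of the Bartnik mass on an open set of data in the strong field regime.

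The proof goes as follows. Suppose $\m(g)\le\m(\bar g)$, and fill in $\Sigma$. By applying \eqref{e-HI} to conformal deformations of both signs, we show that a certain conformal metric $\hat g$ has nonnegative scalar curvature and almost zero mass. The harmonic coordinates of $\hat g$ are then controlled outside a set of small perimeter. For this we use the inequality of Bray, Kazaras, Khuri and Stern \cite{BKKS} and an argument of Dong and Song \cite{DS}. Dong \cite{Dong} used harmonic coordinates of a conformal metric in a similar way for the stability of the Penrose inequality. Such control gives only $\m(g)\ge\m(\bar g)-o(1)$. To remove the error, we add to the inequality of \cite{BKKS} a weighted form of Witten's identity \cite{Witten}, with weights built from $N$. The resulting lower bound for the mass is sharp and stationary at $\bar g$, and the uncontrolled region enters it with the good sign up to negligible terms. A blow-up argument then reduces the theorem to the second variation at $g_0$.

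We do not know how far from round data the conjecture remains true.

In Section 2 we study the second variation. In Section 3 we construct the coordinates and estimate them. In Section 4 we prove Theorems \ref{t-comparison} and \ref{t-main}.

\section{Second variation}

Let $m_0$ and $\Omega$ be as in Theorem \ref{t-comparison}. Fix balls $B_1\Subset B_2\Subset\Omega$ centered at the origin, with radii larger than $m_0/2$. We change $\varphi$ and $N_0$ on a compact subset of $B_1$ so that both are smooth, positive and radial on $\R^3$, and $\varphi$ is superharmonic. Then $g_0=\varphi^4g_e$ is a metric on $\R^3$. Its scalar curvature $R_0$ is nonnegative, is not identically zero, and has compact support in $B_1$.

Let $\HH$ be the space of functions or tensors in $L^6(\R^3)$ with gradient in $L^2$. It is the completion of $C_c^\infty$ in the norm $\|\p h\|_{L^2}$. For a smooth symmetric tensor $h$ with compact support outside $\overline B_1$, define
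$$
Q_0(h)=-\frac12\frac{d^2}{dt^2}\Big|_{t=0}\int N_0R_{g_t}\,dv_{g_t},\qquad g_t=g_0+th.
$$
Since $g_0$ is static outside $B_1$, the first variation vanishes. So $g_t$ may be replaced by any variation with derivative $h$ and compact support outside $\overline B_1$. By Hardy's inequality, $Q_0$ is continuous in the norm of $\HH$, and the linearized scalar curvature $R'$ is continuous from $\HH$ to its dual.

The next lemma is a form of the classical calculation of Zerilli \cite{Zerilli} and Moncrief \cite{Moncrief}. We need it in $\HH$, and we prove it in the quasi-spherical gauge of \cite{B93}.

\begin{lem}\label{l-linear}
Suppose $h\in\HH$ vanishes on $B_2$ and $R'(h)=0$. Then $Q_0(h)\ge0$. If $Q_0(h)=0$, then the linearization at $g_0$ of the Cotton tensor vanishes on $h$.
\end{lem}

\begin{proof}
Decompose $h$ into isotypic components under $SO(3)$. They satisfy the same hypotheses, they are orthogonal for $Q_0$, and their sum converges in $\HH$. Since $g_0$ is conformally flat, it suffices to show that a component $h$ of degree $l$ has $Q_0(h)\ge0$, with equality only if $h$ is a Lie derivative of $g_0$. In this proof, write
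$$
g_0=N^{-2}dr^2+r^2\sigma,\qquad \kappa=\frac{2m_0}r,\qquad N^2=N_0^2=1-\kappa
$$
outside $B_1$, and put $\lambda=l(l+1)$, $\mu=\lambda-2$, $\Lambda=\mu+3\kappa$.

First let $h$ be any smooth tensor of degree $l$ with compact support outside $\overline B_1$. Every symmetric tensor on $\mathbb S^2$ is a function times $\sigma$ plus a Lie derivative of $\sigma$. Hence there is a vector field $Y$, obtained on each sphere linearly from the tangential part of $h$, such that
$$
h-\mathcal L_Yg_0=2\alpha N^{-2}dr^2+2r^2\sigma_{AB}b^Ad\theta^Bdr .
$$
The norms of $\alpha$ and $rb$ in $L^2(dr\,dv_\sigma)$, and of $Y(N)$ in $\HH$, are at most $C_l\|h\|_\HH$. Pulling back by the flow of $Y$ shows that
\begin{equation}\label{e-gauge}
Q_0(h)=Q_0(h-\mathcal L_Yg_0)+\int Y(N)R'(h)\,dv_{g_0}.
\end{equation}
We compute the first term using
$$
g_t=e^{2t\alpha}N^{-2}dr^2+r^2\sigma_{AB}(d\theta^A+tb^Adr)(d\theta^B+tb^Bdr).
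$$
Let $p=-\frac r2\dv_\sigma b$, $p_*=\frac r2\operatorname{curl}_\sigma b$ and $\xi=p-\alpha$. Let $B$ be the trace free part of $\frac12\mathcal L_b\sigma$. The mean curvature and second fundamental form of the coordinate spheres satisfy
$$
H=\frac{2N}re^{-t\alpha}(1+tp),\qquad |\mathrm{II}|^2=\tfrac12H^2+t^2N^2e^{-2t\alpha}|B|_\sigma^2,
$$
and
$$
R_{g_t}=2r^{-2}-2\nu(H)-H^2-|\mathrm{II}|^2-2r^{-2}e^{-t\alpha}\Delta_\sigma e^{t\alpha}.
$$
Differentiating at $t=0$, we get
\begin{equation}\label{e-constraint}
\tfrac12r^2R'(h)=\Lambda p-(\lambda+2)\xi-2rN^2\p_r\xi.
\end{equation}
After the term $\nu(H)$ is integrated by parts, the integrand of $\int NR_{g_t}dv_{g_t}$ with respect to $dr\,dv_\sigma$ is
$$
2e^{t\alpha}+e^{-t\alpha}\big[2N^2(1+tp)^2+2\kappa(1+tp)-t^2r^2N^2|B|_\sigma^2\big].
$$
Therefore
\begin{equation}\label{e-Q0}
Q_0(h-\mathcal L_Yg_0)=\iint\big(r^2N^2|B|^2_\sigma+2\kappa p\xi-2\xi^2\big)\,dr\,dv_\sigma.
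\end{equation}

Now let $h$ be as in the lemma and of degree $l$. By approximation and \eqref{e-gauge}, $Q_0(h)$ equals the right side of \eqref{e-Q0}, and the right side of \eqref{e-constraint} vanishes. In particular $\xi$ and $r\p_r\xi$ are in $L^2(dr\,dv_\sigma)$.

If $l=0$, then $b=0$ and $\p_r(rN^2\xi)=0$. Since $\xi=0$ in $B_2\setminus B_1$, we have $\xi=\alpha=0$. So $h=\mathcal L_Yg_0$ and $Q_0(h)=0$.

Let $l\ge1$. Bochner's formula gives $\int r^2|B|^2_\sigma dv_\sigma=\frac{2\mu}\lambda\int(p^2+p_*^2)dv_\sigma$. Put $\Psi=rN^2\xi/\Lambda$. By \eqref{e-constraint},
$$
p=2\p_r\Psi+\Big(\frac\lambda{N^2}-\frac{6\kappa}\Lambda\Big)\frac\Psi r .
$$
Substituting this and using $r\p_r\kappa=-\kappa$, we obtain
$$
\frac{2\mu}\lambda N^2p^2+2\kappa p\xi-2\xi^2
=\frac{8\mu}\lambda\big(N^2(\p_r\Psi)^2+W\Psi^2\big)+\p_r\Big(\frac{c\Psi^2}r\Big),
$$
where
$$
W=\frac{\lambda\mu^2+3\mu^2\kappa+9\mu\kappa^2+9\kappa^3}{r^2\Lambda^2}>0,\qquad
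c=4\mu-\frac{24\mu\kappa N^2}{\lambda\Lambda}+\frac{2\kappa\Lambda}{N^2}.
$$
We have $c\Psi^2/r=O(r\xi^2)$, whose integral over $\mathbb S^2$ tends to zero along a sequence $r\to\infty$. Hence
$$
Q_0(h)=\frac{2\mu}\lambda\iint\big(N^2p_*^2+4N^2(\p_r\Psi)^2+4W\Psi^2\big)\,dr\,dv_\sigma\ge0 .
$$
If $l\ge2$ and equality holds, then $\Psi=p_*=0$. So $\alpha=0$, $b=0$ and $h=\mathcal L_Yg_0$.

If $l=1$, then $h$ is always a Lie derivative. Indeed, a normal displacement of the spheres by a function $v$ of degree one preserves the gauge, once it is combined with a suitable conformal Killing field on each sphere. It changes $H$ by $\Lambda v/r^2$, and $\Lambda=3\kappa>0$. So we may arrange that $\xi=0$. Then $p=\alpha=0$ by \eqref{e-constraint}, and $b$ is a Killing field on each sphere. The remaining tensor is the Lie derivative of $g_0$ along $\int b\,dr$.
\end{proof}

\section{Harmonic coordinates}

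Suppose Theorem \ref{t-comparison} is false. Then there are static vacuum pairs $(\bar g_i,N_i)\to(g_0,N_0)$ in $C^4_{-\tau}(E)$, and admissible extensions $g_i$ of their boundary data, such that
\begin{equation}\label{e-contra}
\m(g_i)\le\m(\bar g_i),\quad\text{and no isometry fixing $\Sigma$ takes $g_i$ to $\bar g_i$.}
\end{equation}
Since $\bar g_i$ is scalar flat, $\m(\bar g_i)\to m_0$. We assume \eqref{e-contra} until the theorem is proved, and we drop the index $i$. Positive constants $c,C$ do not depend on $i$, limits and $o(1)$ refer to $i\to\infty$, and we pass to subsequences freely.

By an extension operator, extend $(\bar g,N)$ smoothly to $\R^3$ so that it converges to $(g_0,N_0)$ in $C^4_{-\tau}(\R^3)$. The scalar curvature $\bar R$ of $\bar g$ vanishes outside $\Omega$. Glue $(\Omega,\bar g)$ to the extension $g$ using Fermi coordinates. We obtain a manifold $M$ diffeomorphic to $\R^3$ with a Lipschitz metric, again called $g$. It is smooth up to $\Sigma$ from both sides, and the two mean curvatures agree. We regard $\bar R$ as a function on $M$ which is zero outside $\Omega$.

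\begin{rem}\label{r-corner}
We use two standard facts about such corners. First, weak solutions of the Laplace and Dirac equations below are smooth up to $\Sigma$ from both sides. Across $\Sigma$ the functions are $C^1$ and the spinors are continuous.

Second, suppose the scalar curvature is nonnegative on both sides, and the mean curvature from inside is at least that from outside. By Miao \cite{Miao02}, the metric is a limit of smooth asymptotically flat metrics with nonnegative scalar curvature. The convergence is uniform, it is locally $C^2$ away from $\Sigma$, and the masses converge. If the mean curvatures agree, the approximating metrics are uniformly Lipschitz and have uniformly bounded scalar curvature. These approximations are only used with $i$ fixed.
\end{rem}

Let $\mathsf L=-8\Delta_g+\bar R$. Since $\bar R\to R_0$, for large $i$ we have
\begin{equation}\label{e-coercive}
\int_\Omega(8|\nabla v|^2+\bar Rv^2)\,dv_{\bar g}\ge c\|v\|^2_{H^1(\Omega)}.
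\end{equation}
So $\mathsf L$ satisfies the comparison principle, and there is a unique positive $w$ with
$$
\mathsf Lw=0,\qquad w=1-A|x|^{-1}+O(|x|^{-1-\tau'}),\qquad 32\pi A=\int_\Omega\bar Rw\,dv_{\bar g}.
$$
It minimizes $\int_M(8|\nabla w|^2+\bar Rw^2)$ among functions tending to $1$. Comparison with the constant $1$ bounds $\|\nabla w\|_{L^2(M)}$ and $\|w\|_{H^1(\Omega)}$.

\begin{lem}\label{l-w}
We have $w\to1/\varphi$ in $C^2_{\rm loc}(\Omega)$, $A\to m_0/2$, and $c\le w\le C$ on $M$. Moreover, every locally Lipschitz function $v$ tending to zero at infinity satisfies
\begin{equation}\label{e-poincare}
\|v\|_{L^6(\Omega)}\le C\|\nabla v\|_{L^2(M)}.
\end{equation}
\end{lem}

\begin{proof}
{\bf Step 1}. Fix a compact collar $\mathcal C\subset\Omega\setminus B_2$ of $\p B_2$. We claim that there is $\theta>0$ such that, for large $i$, $\p B_2$ is outer-minimizing for every smooth metric $g'$ on $M\setminus B_2$ with
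\begin{equation}\label{e-close}
(1-\theta)g\le g'\le(1+\theta)g,\qquad\|g'-g_0\|_{C^1(\mathcal C)}\le\theta .
\end{equation}
With a fixed cutoff function, construct a metric $g''$ on $\overline\Omega\setminus B_2$ which equals $g'$ on the inner half of $\mathcal C$ and equals $g_0$ outside $\mathcal C$. Let $r$ be the area radius of $g_0$, let $r_2$ be its value on $\p B_2$, and let $\nu$ be the $g''$-unit normal of the coordinate spheres. The field $(r_2/r)\nu$ has positive divergence if $g''=g_0$, and hence also if $\theta$ is small. Its length is at most $1$, and is at most $1-c$ off the inner half of $\mathcal C$. So for small $\theta$, its flux through a surface in $\Omega$ is at most the $g'$-area, and its flux through a part of $\Sigma$ is at most $1-\theta$ times the $g$-area.

Let $\mathcal O\supset B_2$ be a bounded domain with smooth boundary transverse to $\Sigma$. As $\Sigma$ is outer-minimizing, $|\Sigma\cap\mathcal O|_g\le|\p\mathcal O\setminus\Omega|_g$. The divergence theorem on $(\mathcal O\cap\Omega)\setminus B_2$ gives
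$$
|\p B_2|_{g'}\le|\p\mathcal O\cap\Omega|_{g'}+(1-\theta)|\Sigma\cap\mathcal O|_g\le|\p\mathcal O|_{g'},
$$
which proves the claim.

{\bf Step 2}. Solve $\Delta_{g_0}\zeta=-1$ in $\Omega\setminus\overline B_1$ with $\zeta=0$ on $\Sigma$, and with $\zeta$ so negative on $\p B_1$ that $\p_\nu\zeta>0$ on $\Sigma$. Extend $\zeta$ by zero outside $\Omega$. Let $\e=\sup_{\Omega\setminus B_1}|\bar R|=o(1)$. Then, weakly on $M\setminus \overline B_1$,
\begin{equation}\label{e-barrier}
\mathsf L(1+\e\zeta)\ge0\ge\mathsf L(1-\e\zeta).
\end{equation}
Fix $F\in C_c^\infty(B_1)$ and solve $\mathsf Lv=F$ with $v=a|x|^{-1}+O(|x|^{-1-\tau'})$. By \eqref{e-coercive}, interior estimates and \eqref{e-barrier}, we have $|v|\le C$ on $M$ and $v\to v_\infty$ in $C^2_{\rm loc}(\Omega)$. Near $\p B_2$ the spherical mean of $v_\infty$ is $g_0$-harmonic, so it equals $b_0+b_1(1-1/\varphi)$ for some constants $b_0,b_1$. Comparing fluxes gives $a\to b_1m_0/2$.

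For $|t|\le t_0$, with $t_0>0$ independent of $i$, consider $(1+\e\zeta+tv)^4g$ on $M\setminus B_2$. This metric has mass $\m(g)+2ta$ and satisfies \eqref{e-close} with $\theta/2$ in place of $\theta$. By \eqref{e-barrier}, its scalar curvature is nonnegative and its corner has the sign required in Remark \ref{r-corner}. By Step 1, \eqref{e-HI} applies to its smooth approximations, which by \cite{SY} may be taken conformally flat and scalar flat near infinity. Passing to the limit, and then letting $i\to\infty$, we get
$$
m_0+tb_1m_0\ge\m_H\big(\p B_2,(1+tv_\infty)^4g_0\big),\qquad |t|\le t_0 .
$$
Equality holds at $t=0$, so the two sides have the same derivative there. The derivative on the right is linear in $v_\infty$ and invariant under rotations. For the function $1$ it is $2m_0$, by scaling. For $1-1/\varphi$ it is $m_0$, because the deformed metric is Schwarzschild with mass $(1+t)m_0$. Hence $b_0=0$.

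Green's formula on $M$, and on $(B_2,g_0)$, now gives
$$
\int Fw\,dv_{\bar g}=32\pi a\to16\pi b_1m_0=\int F\varphi^{-1}dv_{g_0}.
$$
Since $F$ is arbitrary, every limit of $w$ equals $1/\varphi$ on $B_1$, and on $\Omega$ by unique continuation. It follows that $A\to m_0/2$. The bounds $c\le w\le C$ follow from \eqref{e-barrier}.

Finally, by truncation it suffices to prove \eqref{e-poincare} for $v$ with compact support. The equation for $w$ gives $|\int_\Omega\bar Rwv\,dv_{\bar g}|\le C\|\nabla v\|_{L^2(M)}$. As $\int_\Omega\bar Rw\,dv_{\bar g}\ge c$, the Sobolev-Poincar\'e inequality on $\Omega$ implies \eqref{e-poincare}.
\end{proof}

Put $\hat g=w^4g$ and $U=1/w$. {\it From now on $\nabla$, $\Delta$, $dv$ and norms on $M$ refer to $\hat g$.} The two mean curvatures of $\Sigma$ for $\hat g$ agree. The scalar curvature $\hat R$ is zero on $\Omega$ and equals $w^{-4}R_g\ge0$ outside. Also
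\begin{equation}\label{e-U}
\m(\hat g)=\m(g)-2A\le o(1),\qquad -8\Delta U\,dv=\bar Rw\,dv_{\bar g}.
\end{equation}

Let $\Phi=(u^1,u^2,u^3):M\to\R^3$ be harmonic and asymptotic to a positively oriented asymptotically flat chart \cite{B86}. It is proper, and each point outside a compact set has exactly one preimage. Define
$$
G^{ab}=\la\nabla u^a,\nabla u^b\ra,\qquad e=\frac13\sum_a\frac{|\nabla^2u^a|^2}{|\nabla u^a|}.
$$
Where $\det d\Phi>0$, we use the orthonormal frame $G^{-1/2}\nabla\Phi$ to identify a spinor with a vector in $\mathbb C^2$, up to sign. Fix a unit vector $\psi_0\in\mathbb C^2$, and let $\Dir$ be the Dirac operator.

\begin{lem}\label{l-mass}
There is a spinor with $\Dir\psi=0$, $|\psi|\le1$ and $\psi=\psi_0+O(|x|^{-\tau'})$. We have
\begin{gather}
16\pi\m(\hat g)\ge\int_M\Big(e+\frac13\hat R\sum_a|\nabla u^a|\Big)dv,\label{e-BKKS}\\
2\Delta|\psi|^2=4|\nabla\psi|^2+\hat R|\psi|^2,\qquad16\pi\m(\hat g)=\int_M(4|\nabla\psi|^2+\hat R|\psi|^2)\,dv.\label{e-Witten}
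\end{gather}
In particular $\int_M(e+|\nabla\psi|^2)\,dv\to0$.
\end{lem}

\begin{proof}
For smooth metrics, \eqref{e-BKKS} is the average over $a$ of the inequality in \cite[Theorem 1.2]{BKKS}. That theorem is stated for exterior regions, but the topology is used only to exclude closed components of level sets, and on $\R^3$ the maximum principle does this. The identities \eqref{e-Witten} are those of Witten \cite{Witten}, and $|\psi|\le1$ because $|\psi|^2$ is subharmonic.

For the approximations in Remark \ref{r-corner}, the harmonic functions are bounded in $W^{2,p}_{\rm loc}$ and the spinors in $W^{1,p}_{\rm loc}$, for all finite $p$. Away from $\Sigma$ they converge in $C^2$ and $C^1$ respectively, with uniform asymptotics. So \eqref{e-Witten} passes to the limit, and so does \eqref{e-BKKS} by Fatou's lemma.
\end{proof}

The map $\Phi$ need not be injective. The next lemma, a version of the capacity-volume argument of \cite{DS}, shows that it is almost bijective on the set where it is close to an isometry.

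\begin{lem}\label{l-sheet}
Let $\eta>0$. Let $q:M\to[0,3\eta]$ be locally Lipschitz and tend to zero at infinity, with $\int|\nabla q|^2dv\le D$. Suppose that $\frac12I\le G\le2I$ on $\{q<3\eta\}$. Let $n_t(y)$ be the number of preimages of $y$ in $\{q<t\}$, and let $\chi=\min\{1,(2-q/\eta)_+\}$. Then, with $C$ depending only on $\eta$:
\begin{enumerate}
\item[(i)] $\vol\{\eta\le q<2\eta\}\le CD^3$ and $\int|\nabla\chi|\,dv\le CD^2$.
\item[(ii)] $\int_{\R^3}|n_t-1|\,dy\le CD^3$ for $\eta\le t\le2\eta$.
\item[(iii)] If $v$ is locally Lipschitz on $M$ and tends to zero at infinity, then
$$
\|v\|_{L^6(\{q<2\eta\})}\le C\|\nabla v\|_{L^2(\{q<2\eta\})}+CD^{1/2}\sup|v|.
$$
\end{enumerate}
\end{lem}

\begin{proof}
For a locally Lipschitz $F$ with support in $\{q<3\eta\}$, put $\Phi_\#F(y)=\sum_{\Phi(x)=y}F(x)$. Since $\Phi$ is proper and is a local diffeomorphism there, $\Phi_\#F$ is locally Lipschitz and $\int|\p\Phi_\#F|\,dy\le C\int|\nabla F|\,dv$.

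Let $a(t)$ be the area of $\{q=t\}$, and put $\vartheta(t)=\int(n_t-1)\,dy$ and $D(t)=\int_{\{q<t\}}|\nabla q|^2dv$ for $0<t<3\eta$. The last two functions are finite and nondecreasing, and $\vartheta(t')-\vartheta(t)$ is comparable to $\vol\{t\le q<t'\}$. Apply the $L^1$ Sobolev inequality to $\Phi_\#F-1$, where $F$ is a cutoff function of $q$ which increases to the indicator of $\{q<t\}$. Since $n_t$ is an integer, for almost every $t$ we get
\begin{equation}\label{e-iso}
|\vartheta(t)|\le\int|n_t-1|\,dy\le\int|n_t-1|^{3/2}dy\le Ca(t)^{3/2}.
\end{equation}
The coarea formula and the Schwarz inequality give $a^2\le C\vartheta'D'$. Thus $|\vartheta|^{4/3}\le C\vartheta'D'$ almost everywhere. If $\vartheta$ has one sign and $|\vartheta|\ge\vartheta_0>0$ on an interval $\mathcal I$, it follows that
$$
|\mathcal I|^2\le CD\int_{\mathcal I}\vartheta'|\vartheta|^{-4/3}dt\le CD\vartheta_0^{-1/3}.
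$$
Let $\eta\le t\le2\eta$. Take $\mathcal I=(0,t)$ if $\vartheta(t)<0$, and $\mathcal I=(t,3\eta)$ if $\vartheta(t)>0$. This shows that $|\vartheta(t)|\le CD^3$. The first part of (i) follows, and the second follows by the Schwarz inequality. In particular \eqref{e-iso} holds at some $t\in(\eta,2\eta)$ with $a(t)\le CD^2$. Together with (i), this gives (ii).

For (iii), we may assume that $v$ has compact support. Let $\mathcal V=\int\chi^{3/2}v^6dv$. The Sobolev inequality for $\Phi_\#(\chi v^4)$ gives
$$
\mathcal V^{2/3}\le C\mathcal V^{1/2}\|\nabla v\|_{L^2(\{q<2\eta\})}+CD^2\sup v^4 .
$$
This and (i) imply (iii).
\end{proof}

The same constructions for $(\R^3,\bar g)$ give $\bar w$, $\bar U$, $\bar G$ and $\bar\psi$. By weighted Schauder theory, the scalar flat metrics $\bar w^4\bar g$ converge to $g_e$, and they have global harmonic coordinates converging to the standard ones. {\it We use these coordinates on $\R^3$, and so on $\Omega$, from now on.} Then
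$$
(\bar G-I,\ \bar\psi-\psi_0,\ \bar U-\varphi,\ N-N_0)\to0\quad\text{in }C^3_{-\tau}(\R^3).
$$
In these coordinates $\Omega$ depends on $i$, but it converges in $C^3$, so the constants in the inequalities on $\Omega$ used below are uniform. Limits of functions on $\Omega$ are taken through the change of coordinates.

On $\Omega$ put $X=\Phi-x$. We compose $\Phi$ with a proper rigid motion so that $\|X\|_{H^1(\Omega)}$ is least, and choose $\psi$ afterwards. Then
\begin{equation}\label{e-normal}
X\text{ is orthogonal in }H^1(\Omega)\text{ to the Euclidean Killing fields.}
\end{equation}
Define
$$
k=(G,\psi)-(\bar G,\bar\psi)\circ\Phi,\qquad V=U-\bar U\circ\Phi .
$$
Here $k$ is defined where $\det d\Phi>0$, with the sign of $\psi$ which makes $|k|$ least. The function $V$ is uniformly bounded. Fix $\eta=1/100$. Let $q=\min\{|k|,3\eta\}$ where $\det d\Phi>0$, and $q=3\eta$ elsewhere. This function is locally Lipschitz, and Lemma \ref{l-sheet} applies to it with
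$$
D=\int_{\{q<3\eta\}}|\nabla k|^2dv+\int_{\{q=3\eta\}}e\,dv.
$$
Let $\chi$ and $n_t$ be as in that lemma. On $\{q<3\eta\}$ we use $y=\Phi$ as local coordinates, with derivatives $\p$ and volume element $dy=\sqrt{\det G}\,dv$. Finally, define $\delta\ge0$ by
$$
\delta^2=D+\|w-\bar w\|^2_{L^2(\Omega)}.
$$

\begin{lem}\label{l-est}
We have $\delta\to0$, and:
\begin{enumerate}
\item[(i)] $\int_M(1-\chi)|d\Phi|^2\la\Phi\ra^{-2}dv\le CD^2$.
\item[(ii)] $\vol(\Omega\cap\{q\ge\eta\})\le C\delta^6$ and $\|X\|_{H^1(\Omega)}\le C\delta$.
\item[(iii)] The norm of $\dist(\Phi,\R^3\setminus\Omega)$ in $L^{6/5}(\{q<2\eta\}\setminus\Omega)$ is at most $o(1)\delta$.
\item[(iv)] $\|\nabla V\|_{L^2(M)}+\|(k,V)\|_{L^6(\{q<2\eta\})}+\|w-\bar w\|_{H^1(\Omega)}\le C\delta$.
\end{enumerate}
Moreover, $\delta>0$ for large $i$.
\end{lem}

\begin{proof}
The function $\min\{|G-I|,12\eta\}$ has Dirichlet integral at most $C\int e\,dv=o(1)$, and it is less than $4\eta$ on $\{q<3\eta\}$. Lemma \ref{l-sheet}(ii), applied to this function with $4\eta$ in place of $\eta$, gives $\int_{\{q<3\eta\}}\la\Phi\ra^{-2-2\tau}dv\le C$. On $\{q<3\eta\}$ we have
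\begin{equation}\label{e-dk}
|\nabla k|^2\le C(e+|\nabla\psi|^2)+o(1)\la\Phi\ra^{-2-2\tau},
\end{equation}
because $e$ controls $|\nabla G|^2$ and the square of the connection of the frame. So $D\to0$ by Lemma \ref{l-mass}, and $\delta\to0$ by Lemma \ref{l-w}.

(i) Multiply $\Delta u^a=0$ by $(1-\chi)\arctan u^a$, integrate, and use Lemma \ref{l-sheet}(i).

(ii) Apply \eqref{e-poincare} to $q$ and to $(|\nabla u^a|^{1/2}-2)_+$. Both have Dirichlet integral at most $CD$. Hence
$$
\int_{\Omega\cap\{q\ge\eta\}}(1+|d\Phi|^3)\,dx\le CD^3 .
$$
On $\Omega$ we have $g=\bar g$, so that
\begin{equation}\label{e-frozen}
G=(\bar w/w)^4\,d\Phi\,\bar G(x)\,d\Phi^T .
\end{equation}
Since $\bar G\to I$ in $C^1$, on $\Omega\cap\{q<\eta\}$ this implies
$$
\dist(d\Phi,SO(3))\le C(q+|w-\bar w|)+o(1)(|X|+|dX|).
$$
By the rigidity estimate of Friesecke, James and M\"uller \cite[Theorem 3.1]{FJM}, the $L^2(\Omega)$ distance from $d\Phi$ to some constant rotation is at most $C\|\dist(d\Phi,SO(3))\|_{L^2(\Omega)}$. By our normalization of $\Phi$, we obtain $\|X\|_{H^1}\le C\delta+o(1)\|X\|_{H^1}$.

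(iii) Let $d$ be a defining function of $\Omega$, bounded in $C^2(\R^3)$, whose positive part is comparable to $\dist(\cdot,\R^3\setminus\Omega)$. Put $p=d_+^{6/5}\in C^{1,1/5}(\R^3)$, and fix $\theta>0$. On $\Omega\cap\{q<\eta\}$, where $dX$ is bounded,
$$
|p(\Phi)\det d\Phi-p-\dv(pX)|\le C|X|^{6/5}1_{\{d<\theta\}}+C_\theta(|X|^2+|dX|^2).
$$
We have $\int_\Omega\dv(pX)\,dx=0$, and $\int_{\{q<2\eta\}}p(\Phi)\,dy=\int_\Omega p\,dx+O(D^3)$ by Lemma \ref{l-sheet}(ii). Subtracting the integral over $\Omega\cap\{q<\eta\}$ and using (ii), we find
$$
\int_{\{q<2\eta\}\setminus\Omega}p(\Phi)\,dy\le C\theta^{2/5}\delta^{6/5}+C_\theta\delta^2 .
$$
Since $\theta$ is arbitrary, (iii) follows.

(iv) The bound for $k$ is Lemma \ref{l-sheet}(iii) with $v=q$. By \eqref{e-U},
$$
8\int|\nabla V|^2dv=\int_\Omega\bar RwV\,dv_{\bar g}-8\int\la\nabla(\bar U\circ\Phi),\nabla V\ra\,dv.
$$
In the last integral, insert the factor $\chi$ and replace $G$ by $\bar G\circ\Phi$. By (i) and the bound for $k$, the error is at most $C\delta\|\nabla V\|_{L^2}$. Now integrate by parts in $y$ and use the equation for $\bar U$. With $\varsigma=\bar R\bar w\sqrt{\det\bar g}$ we get
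$$
8\int|\nabla V|^2dv\le\int_\Omega\bar RwV\,dv_{\bar g}-\int\chi\,\varsigma(\Phi)V\,dy+C\delta\|\nabla V\|_{L^2}+CD^2 .
$$
The function $\varsigma$ is uniformly Lipschitz and vanishes outside $\Omega$. By (iii) and Lemma \ref{l-sheet}(iii), the part of the second integral outside $\Omega$ is at most $C\delta(\|\nabla V\|_{L^2}+\delta)$ in absolute value. On $\Omega$, by (ii), the coefficients of $V$ in the two integrals differ by $O(\delta)$ in $L^2$, and $\|V\|_{L^2(\Omega)}\le C\delta$. Hence $\|\nabla V\|_{L^2}\le C\delta$. The other bounds follow from Lemma \ref{l-sheet}(iii) and from $U-\bar U=V+\bar U\circ\Phi-\bar U$ on $\Omega$.

If $\delta=0$, then $q$, $V$ and $X$ vanish identically. So $\Phi$ is a diffeomorphism which is the identity on $\Omega$, and $\Phi^*\bar g=g$. This is excluded by \eqref{e-contra}.
\end{proof}

\section{Minimality and rigidity}

Let $s=\frac12\inf N_0\varphi^2>0$, and define functions on $\R^3$ by
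$$
\beta=N\bar U,\qquad f=|\bar\psi|^{-2}\Big(N\bar U^2-\frac s3\sum_a\sqrt{\bar G^{aa}}\Big).
$$
Then $f\ge c$, and $\beta-1$ and $f-(1-s)$ converge in $C^3_{-\tau}$. We write $f,\beta$ also for $f\circ\Phi,\beta\circ\Phi$. On $M$, put
\begin{align*}
\rho&=\frac s3\sum_a|\nabla u^a|+f|\psi|^2,\\
\mathcal F&=se+4f|\nabla\psi|^2+4\operatorname{Re}\la\nabla_{\nabla f}\psi+\nabla f\cdot\Dir\psi,\psi\ra-8\la\nabla\beta,\nabla U\ra,\\
J&=\int_M\mathcal F\,dv+\int_\Omega\bar Rw\beta\,dv_{\bar g}.
\end{align*}
The term with $\Dir\psi$ is zero here, but it matters when $\psi$ is varied. Let $\bar\rho$ and $\bar J$ be the corresponding quantities for $\bar g$. The weights were chosen so that $\bar\rho\bar U^{-2}=N$ and $\bar\rho\bar U^{-1}=\beta$.

\begin{lem}\label{l-J}
We have $16\pi\m(g)\ge J+\int_M\rho\hat R\,dv$ and $16\pi\m(\bar g)=\bar J$.
\end{lem}

\begin{proof}
Multiply the first identity in \eqref{e-Witten} by $f$, multiply the equation in \eqref{e-U} by $\beta$, and integrate. Since $\tau+\tau'>1$, this gives
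\begin{align*}
16\pi(1-s)\m(\hat g)&=\int_M\big(4f|\nabla\psi|^2+f\hat R|\psi|^2+2\la\nabla f,\nabla|\psi|^2\ra\big)dv,\\
32\pi A&=-8\int_M\la\nabla\beta,\nabla U\ra\,dv+\int_\Omega\bar Rw\beta\,dv_{\bar g}.
\end{align*}
Add these to $s$ times \eqref{e-BKKS}. For $\bar g$ we have $\hat R=0$, the harmonic coordinates have no critical points, and their level sets are planes. In this case each inequality in the proof of \eqref{e-BKKS} in \cite{BKKS} is an equality.
\end{proof}

We now regard $Z=(G,\psi,U)$ as a free function of $y$. It determines metrics $\hat g=G^{-1}$ and $g_Z=U^4G^{-1}$. Taking $u^a=y^a$, we can write $\mathcal F\,dv=L(y,Z,\p Z)\,dy$. The same formula holds on the subset $\{q<3\eta\}$ of $M$. Let $\bar Z=(\bar G,\bar\psi,\bar U)$, so that $g_{\bar Z}=\bar g$. For a variation $\dot Z=(\dot G,\dot\psi,\dot U)$ of $\bar Z$, let $\dot g$ be the variation of $g_Z$.

\begin{lem}\label{l-identity}
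Suppose $Z-\bar Z$ is smooth, small and compactly supported in $\R^3$. Then
\begin{equation}\label{e-identity}
\int L\,dy=\bar J+\int\mathcal S\,dv-\int\rho U^{-2}R_{g_Z}dv_{g_Z}-8\int(\rho U^{-1}-\beta)\Delta U\,dv,
\end{equation}
where $\mathcal S=\frac s3\sum_a(\Delta y^a)^2/|\nabla y^a|+4f|\Dir\psi|^2$. The Euler-Lagrange expression $T$ of $L$ at $\bar Z$ is given by
\begin{equation}\label{e-T}
T\cdot\dot Z\,dy=\big(-\la S,\dot g\ra_{\bar g}+N\bar R\,\dot U/\bar U\big)dv_{\bar g},
\end{equation}
where $S=\nabla^2_{\bar g}N-(\Delta_{\bar g}N)\bar g-N\Ric_{\bar g}+\frac12N\bar R\bar g$. In particular $T$ vanishes outside $\Omega$, and it converges in $C^1$ to a limit $T_0$ supported in $B_1$.
\end{lem}

\begin{proof}
Let $u$ be a function without critical points, and let $K$ be the Gaussian curvature of its level sets. The Bochner, Gauss and Lichnerowicz formulas give
\begin{gather*}
2\dv\Big(\nabla|\nabla u|-\Delta u\frac{\nabla u}{|\nabla u|}\Big)=\frac{|\nabla^2u|^2-(\Delta u)^2}{|\nabla u|}+(\hat R-2K)|\nabla u|,\\
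\dv\Big(\sum_j\operatorname{Re}\la\nabla_{e_j}\psi+e_j\cdot\Dir\psi,\psi\ra e_j\Big)=|\nabla\psi|^2+\tfrac14\hat R|\psi|^2-|\Dir\psi|^2,
\end{gather*}
where $e_j$ is an orthonormal frame. Hence $\mathcal F+\rho\hat R-\mathcal S-8\beta\Delta U$ is a divergence plus $\frac{2s}3\sum_aK_a|\nabla y^a|$. By the coarea formula and the Gauss-Bonnet theorem on the coordinate planes, its integral does not change under compactly supported changes of $Z$. At $\bar Z$ the integral is $\bar J$. Since
\begin{equation}\label{e-conformal}
R_{g_Z}dv_{g_Z}=(U^2\hat R-8U\Delta U)\,dv,
\end{equation}
we obtain \eqref{e-identity}.

Differentiate \eqref{e-identity} at $\bar Z$. The term $\mathcal S$ vanishes to second order, and the variation of $\int NR_{g_Z}dv_{g_Z}$ is $\int\la S,\dot g\ra dv_{\bar g}$. By \eqref{e-U} for $\bar g$, the remaining terms have integrand
$$
\big(\bar U^{-1}(\rho U^{-1})^{\textstyle\cdot}-(\rho U^{-2})^{\textstyle\cdot}\big)\bar R\,dv_{\bar g}=N\bar R\,\dot U\bar U^{-1}dv_{\bar g}.
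$$
This proves \eqref{e-T}. Both $S$ and $\bar R$ vanish where the metric is static vacuum.
\end{proof}

Next we write down two Taylor expansions. For $Z=\bar Z+(k,V)$ with $|k|<3\eta$, we have
\begin{equation}\label{e-taylor}
L(y,Z,\p Z)=L(y,\bar Z,\p\bar Z)+L^1+a(\p k,\p k)+\ell .
\end{equation}
The terms are as follows.
\begin{itemize}
\item $L^1$ is the linear part. It equals $T\cdot(k,V)+\p_b(Y^b\cdot(k,V))$ with $Y^b=O(\la y\ra^{-1-\tau})$.
\item $a$ is the quadratic form in $(\p G,\p\psi)$ given by $(se+4f|\nabla\psi|^2)/\sqrt{\det G}$. It is bounded and uniformly positive definite.
\item $\ell$ is a bilinear form in $k$ and $(\p k,\p V)$ with coefficients $O(\la y\ra^{-1-\tau})$, plus a quadratic form in $k$ with coefficients $O(\la y\ra^{-2-2\tau})$.
\end{itemize}
We do not need $V$ to be small, since $U$ enters $L$ only linearly through $\p U$. The coefficients of $a$ and $\ell$ are continuous functions of $(y,k)$, and they converge locally uniformly as $i\to\infty$. Let $a_0$ and $\ell_0$ be the limiting forms, with coefficients taken at $k=0$.

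On $\Omega$, by \eqref{e-frozen}, $V$ and the $G$-component of $k$ are functions of $x$ and $j=(X,dX,w-\bar w)$ which vanish at $j=0$. Since $T$ has no $\psi$-component, the same is true of
$$
P=T(\Phi)\cdot(k,V)\det d\Phi+\bar R\sqrt{\det\bar g}\,\big(w\beta(\Phi)-N(x)\big).
$$
Write $P=P^1+P^2+o(|j|^2)$, where $P^1$ is linear and $P^2$ is quadratic in $j$. The expansion is uniform in $i$ because $T$ converges in $C^1$. The limit $P^2_0$ of $P^2$ vanishes for $x\notin B_1$. To first order in $j$, \eqref{e-frozen} says that $\dot g=-\mathcal L_X\bar g$, and $w\beta(\Phi)-N$ equals $X(N)-NV/\bar U$. Since $\dv_{\bar g}S=\frac12\bar R\,dN$ and $S=0$ on $\Sigma$, \eqref{e-T} gives
\begin{equation}\label{e-P1}
\int_\Omega P^1dx=\int_\Omega\big(\la S,\mathcal L_X\bar g\ra_{\bar g}+\bar R\,X(N)\big)dv_{\bar g}=0 .
\end{equation}

\begin{lem}\label{l-limit}
There are $\dot Z=(\dot k,\dot U)\in\HH$, with $\dot k=(\dot G,\dot\psi)$, and $\dot X,\dot w\in H^1(\Omega)$ such that the following are true along a subsequence.
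\begin{enumerate}
\item[(i)] $(X,w-\bar w)/\delta\to(\dot X,\dot w)$ weakly in $H^1(\Omega)$, strongly in $L^2(\Omega)$, and in $C^1_{\rm loc}(\Omega)$. On $\Omega$,
\begin{equation}\label{e-rel}
\dot w=-\varphi^{-2}(\dot U+\dot X(\varphi)),\qquad \dot g:=4\varphi^3\dot Ug_e-\varphi^4\dot G=-\mathcal L_{\dot X}g_0 .
\end{equation}
\item[(ii)] Put $\dot\jmath=(\dot X,d\dot X,\dot w)$ and
$$
Q_1=\int_{\R^3}\ell_0(\dot Z)\,dy+\int_{B_2}P_0^2(\dot\jmath)\,dx,\qquad Q=Q_1+\int_{\R^3}a_0(\p\dot k,\p\dot k)\,dy.
$$
Then $Q\le0$ and $c\limsup D/\delta^2+Q_1\le0$.
\item[(iii)] $(\dot Z,\dot X)$ is a weak solution on $\R^3$ of the linearization, at $Z_0=(I,\psi_0,\varphi)$ and $X=0$, of the equations
$$
\Delta y^a=0,\quad\Dir\psi=0,\quad\hat R=0,\quad\mathcal E:=8\Delta U\,dv+U^{-1}(x+X)_*(R_0\,dv_{g_0})=0 .
$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal W=\{n_\eta=n_{2\eta}=1\}\subset\R^3$. By Lemma \ref{l-sheet}(ii), both $\R^3\setminus\mathcal W$ and its preimage in $\{q<2\eta\}$ have volume $O(\delta^6)$. On $\mathcal W$, let $\Xi$ and $\Xi'$ be the values of $(k,V)/\delta$ and $\p(k,V)/\delta$ at the unique preimage in $\{q<\eta\}$. Extend both by zero. By Lemma \ref{l-est}, $\Xi$ is bounded in $L^6$ and $\Xi'$ is bounded in $L^2$.

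The function $\Phi_\#(\chi(k,V))/\delta$ and its gradient differ from $\Xi$ and $\Xi'$ by $O(\delta^3)$ in $L^1(\R^3)$. So this function is bounded in $W^{1,1}_{\rm loc}$. By Rellich's theorem there is $\dot Z\in\HH$ such that $\Xi\to\dot Z$ in $L^1_{\rm loc}$ and $\Xi'\rightharpoonup\p\dot Z$ in $L^2$. The $L^6$ bound improves this to
\begin{equation}\label{e-strong}
\la y\ra^{-1-\tau}(\Xi-\dot Z)\to0\quad\text{in }L^2(\R^3).
\end{equation}

(i) On $\Omega$ we have $\mathsf L(w-\bar w)=0$ and $\dv_{\bar g}(w^2\nabla_{\bar g} X)=\dv_{\bar g}((\bar w^2-w^2)\nabla_{\bar g} x)$. The convergence follows from Lemma \ref{l-est} and interior estimates. The relations \eqref{e-rel} are the linearizations of $U=1/w$ and \eqref{e-frozen}.

(ii) We claim that
\begin{equation}\label{e-expand}
J-\bar J=\mathcal A+\delta^2Q_1+o(\delta^2),
\end{equation}
where
$$
\mathcal A=\int\chi\,a(\p k,\p k)\,dy+\int(1-\chi)(se+4f|\nabla\psi|^2)\,dv .
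$$
First consider $\int(1-\chi)\mathcal F\,dv$. By Lemma \ref{l-est}(i), the gradients of $f\circ\Phi$, $\beta\circ\Phi$ and $\bar U\circ\Phi$ have norm $O(D)$ in $L^2((1-\chi)dv)$. Since $|\psi|\le1$, the terms not included in $\mathcal A$ are bounded by
$$
CD\big(\|\nabla\psi\|_{L^2}+\|\nabla V\|_{L^2}+D\big)=o(\delta^2).
$$

In $\int\chi L\,dy$ we use \eqref{e-taylor}. By Lemma \ref{l-sheet}(ii), the first term contributes $\int_{\R^3}L(y,\bar Z,\p\bar Z)\,dy+O(D^3)$. The term $\ell$ contributes $O(\delta^4)$ over $\R^3\setminus\mathcal W$. Over $\mathcal W$ it contributes $\delta^2\int\ell_0(\dot Z)\,dy+o(\delta^2)$, by \eqref{e-strong} and the weak convergence of $\Xi'$. Integration by parts and Lemma \ref{l-sheet}(i) give
$$
\int\chi L^1dy=\int\chi\,T(\Phi)\cdot(k,V)\,dy+O(D^2).
$$
There is no boundary term at infinity because $\tau+\tau'>1$. Since $|T|\le C\dist(\cdot,\R^3\setminus\Omega)$, the part of the last integral outside $\Omega$ is $o(\delta^2)$ by Lemma \ref{l-est}(iii) and (iv).

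It remains to combine the part inside $\Omega$ with the last terms of $J$ and $\bar J$. Let $\Omega'\subset\Omega$ be the set where $q\ge\eta$ or $|X|\ge\dist(B_1,\p B_2)$. It has volume $O(\delta^6)$, by Lemma \ref{l-est}(ii) and the Sobolev inequality. The combined integrand is bounded, and it equals $P$ off $\Omega'$. Also $\int_{\Omega'}|P^1|\,dx=O(\delta^4)$. So by \eqref{e-P1} the combined integral is
$$
\int_{\Omega\setminus\Omega'}(P-P^1)\,dx+O(\delta^4).
$$
Off $B_2\cup\Omega'$ we have $|P-P^1|\le o(1)|j|^2$, because $T$ and $\bar R$ tend to zero in $C^1$ outside $B_1$. On $B_2$, $j/\delta$ converges uniformly by (i). So the integral is $\delta^2\int_{B_2}P_0^2(\dot\jmath)\,dx+o(\delta^2)$, and \eqref{e-expand} is proved.

By Lemma \ref{l-J}, \eqref{e-contra} and \eqref{e-expand},
\begin{equation}\label{e-key}
\delta^{-2}\Big(\mathcal A+\int\rho\hat R\,dv\Big)+Q_1\le o(1).
\end{equation}
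Weak lower semicontinuity on $\mathcal W$ gives $\liminf\mathcal A/\delta^2\ge\int a_0(\p\dot k,\p\dot k)\,dy$. By \eqref{e-dk} and Lemma \ref{l-est}(i), we also have $\mathcal A\ge cD-CD^2$. This proves (ii).

(iii) The first two equations are of first order in $(G,\psi)$ and linear in the derivatives. They hold for $Z$ almost everywhere on $\mathcal W$, and they hold for $\bar Z$. Subtract, divide by $\delta$, and take weak limits.

Let $F\in C_c^\infty(\R^3)$. Since $\rho\ge c$ on the support of $\chi$ and $\hat R\ge0$, \eqref{e-key} gives $\int\chi F(\Phi)\hat R\,dv=O(\delta^2)$. In local coordinates, $\hat R\,dv$ is the divergence of an expression linear in $\p G$, plus an expression quadratic in $\p G$. This remains true weakly across $\Sigma$, because the mean curvatures agree. Integrate by parts. The term containing $\nabla\chi$ is $O(D)$. Subtract the corresponding integral for $\bar G$, which is zero, and divide by $\delta$. The limit is the linearization of $\hat R=0$, tested against $F$.

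Finally, \eqref{e-U} gives $8\int\la\nabla U,\nabla(F\circ\Phi)\ra dv=\int_\Omega\bar RwF(\Phi)\,dv_{\bar g}$. By Lemma \ref{l-est}(i), inserting $\chi$ on the left causes an error $O(D)$. The same subtraction gives the last equation.
\end{proof}

\begin{lem}\label{l-zero}
The limits $\dot Z$, $\dot X$ and $\dot w$ vanish.
\end{lem}

\begin{proof}
The second derivatives of a vector field can be expressed through the field, its first derivatives, and the first derivatives of the Lie derivative of $g_0$. So $\dot X\in H^2(\Omega)$ by \eqref{e-rel}. Extend it to an $H^2$ field with compact support in $\R^3$, and put
$$
h=\dot g+\mathcal L_{\dot X}g_0 .
$$
Then $h\in\HH$, and $h=0$ on $\Omega$. We claim that
\begin{equation}\label{e-claim}
R'(h)=0,\qquad Q=Q_0(h).
\end{equation}

Regard $h,\dot X,\dot\psi,\dot U$ as independent variables, with $h=0$ on $\Omega$. They determine $\dot G$ and $\dot w$, and hence $Q$. Suppose first that they are smooth with compact support, but satisfy no equation. Work with $(g_0,N_0)$ in place of $(\bar g,N)$. Let $g_t=g_0+th$ and $\Phi_t=x+t\dot X$. Define $Z_t$ by
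$$
U_t=\varphi+t\dot U,\qquad\psi_t=\psi_0+t\dot\psi,\qquad g_{Z_t}=(\Phi_t)_*g_t ,
$$
and let $J(t)$ be the corresponding value of $J$, with $w=1/(U_t\circ\Phi_t)$. Then \eqref{e-frozen} holds on $\Omega$. So \eqref{e-taylor} and \eqref{e-P1} give $J(t)-J(0)=t^2Q+o(t^2)$. On the other hand, \eqref{e-identity} can be written as
$$
J(t)-J(0)=\int\mathcal S\,dv-\int_E(\rho U^{-2})\circ\Phi_t\;R_{g_t}dv_{g_t}-\int(\rho U^{-1}-\beta)\,\mathcal E .
$$
Denote derivatives at $t=0$ by primes. Comparing the coefficients of $t^2$, and differentiating \eqref{e-conformal}, we find
\begin{align*}
Q={}&Q_0(h)+\int\Big(\frac s3\sum_a|(\Delta y^a)'|^2+4f|(\Dir\psi)'|^2\Big)dy\\
&-\int\big((\rho U^{-2})\circ\Phi_t\big)'R'(h)\,dv_{g_0}-\int(\rho U^{-1})'\,\mathcal E',\\
R'(h)\,dv_{g_0}={}&\varphi^2\hat R'\,dy-\varphi\,\mathcal E'.
\end{align*}
The factors multiplying $R'(h)$ and $\mathcal E'$ in the first formula involve no derivatives of $\dot Z$. So all terms are continuous for $h,\dot\psi,\dot U$ in $\HH$ and $\dot X$ in $H^2$ with fixed compact support, the last two integrals being pairings of $\HH$ with its dual. By density, both formulas hold for our limits. Lemma \ref{l-limit}(iii) now gives \eqref{e-claim}.

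Since $Q\le0$, Lemma \ref{l-linear} shows that the linearized Cotton tensor vanishes on $h$. By invariance under diffeomorphisms and conformal changes, the linearized Cotton tensor of $g_e$ vanishes on $\dot G$. The linearizations of $\Delta y^a=0$ and $\hat R=0$ give $\dv\dot G=\frac12d\tr\dot G$ and $\Delta_{g_e}\tr\dot G=0$. As $\dot G\in L^6$, it is trace free and divergence free. The Cotton equation then reads
$$
\p_c\Delta_{g_e}\dot G_{ab}=\p_b\Delta_{g_e}\dot G_{ac}.
$$
Taking the divergence in $c$ gives $\Delta_{g_e}^2\dot G=0$, and so $\dot G=0$. Now $\dot\psi$ is a Euclidean harmonic spinor in $L^6$, and so $\dot\psi=0$.

By \eqref{e-rel}, $\dot X$ agrees on $\Omega$ with a conformal Killing field $Y$ of $\R^3$, and
$$
\dot U=-Y(\varphi)-\tfrac16\varphi\dv_{g_e}Y\quad\text{on }\Omega .
$$
Outside $\overline B_1$, the left side is harmonic by Lemma \ref{l-limit}(iii), and the right side is harmonic by conformal covariance. So the equality holds on $\R^3$. The field $Y$ is a polynomial of degree at most two, $Y(\varphi)$ is bounded, and $\dot U\in L^6$. Hence the affine function $\dv_{g_e}Y$ is constant. Then $Y$ is affine and $Y(\varphi)\to0$ at infinity, so the constant is zero. Thus $Y$ is a Killing field, and $Y=0$ by \eqref{e-normal}. It follows that $\dot U=0$ and $\dot w=0$.
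\end{proof}

\begin{proof}[Proof of Theorem \ref{t-comparison}]
If either (i) or (ii) fails for arbitrarily small $\e$, we have a sequence as in \eqref{e-contra}, and $\delta>0$ by Lemma \ref{l-est}. By Lemma \ref{l-zero}, $Q_1=0$ and $\dot w=0$. Lemma \ref{l-limit} then gives $D/\delta^2\to0$ and $\|w-\bar w\|^2_{L^2(\Omega)}/\delta^2\to0$. But the sum of these two ratios is $1$, by the definition of $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $m_0=\frac{r_0}2(1-\frac14r_0^2H_0^2)\in(0,r_0/2)$. Let $\Omega$ be the coordinate ball whose boundary lies outside the horizon and has area radius $r_0$. Fix $\alpha\in(0,1)$ and $\tau\in(\frac12,1)$.

By the main theorem of \cite{AAEH}, all data sufficiently close to $(r_0^2\sigma,H_0)$ in $C^{2,\alpha}\times C^{1,\alpha}$ are induced by a static vacuum pair $(\bar g,N)$ on $E$. This pair tends to $(g_0,N_0)$ in $C^{2,\alpha}_{-\tau}$ as the data tend to $(r_0^2\sigma,H_0)$. In a harmonic type gauge, the static equations with these boundary conditions form an elliptic boundary value problem \cite{AK,AH22}. So by Schauder estimates, the pair is smooth if the data are smooth, and it is as close to $(g_0,N_0)$ in $C^4_{-\tau}$ as we wish if $\e$ is small.

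For small $\e$ the coordinate spheres foliate $(E,\bar g)$ and have positive mean curvature. By the divergence theorem for their unit normal, $\Sigma$ is outer-minimizing. Thus $\bar g$ is admissible. Parts (i) and (ii) now follow from the corresponding parts of Theorem \ref{t-comparison}.
\end{proof}

\begin{rem}
The outer-minimizing property of $g$ was used only in Step 1 of Lemma \ref{l-w}. The constant $\e$ comes from a compactness argument and is not explicit. In particular we do not claim that it is uniform as $H_0$ tends to $0$ or to $2/r_0$.
\end{rem}

\end{document}
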